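\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Hol}{\operatorname{Hol}}
\newcommand{\hol}{\operatorname{hol}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\fB}{\mathfrak B}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Limiting configurations, pleated surfaces and the universality of Higgs rays}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the monodromy $\rho_t$ of a ray of Higgs bundles $(P,t\Phi)$ for a simple Lie group of real rank one, assuming that $\operatorname{tr}\Phi^2$ has simple zeros and no horizontal saddle connection. We show that for large $t$ it is the holonomy of a pleated surface. Up to exponentially small errors, the shears are the real periods of a Teichm\"uller geodesic at time $\log t$, and the bending is the unitary connection solving Hitchin's equation. For $\SU(1,2)$ the parabolic weights of the limiting configuration become Cartan invariants of ideal triangles. For $\SL(2,\C)$ we deduce that, on any fixed Riemann surface, almost every ray is dense in the whole character variety modulo the mapping class group. In particular, almost every ray enters and leaves quasi-Fuchsian space infinitely often.
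\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a compact connected Riemann surface of genus $g\ge2$, and let $G$ be a connected simple linear Lie group of real rank one. Examples are $\mathrm{SO}_0(1,n)$, $\SU(1,n)$, $\mathrm{Sp}(1,n)$, $F_4^{-20}$ and $\SL(2,\C)$. A polystable $G$-Higgs bundle $(P,\Phi)$ determines a ray $(P,t\Phi)$, $t>0$. For each $t$, Hitchin's equation
\[
F_{\nabla_t}+t^2[\Phi\wedge\Phi^*]=0
\]
has a solution \cite{Hit87,Sim88,GGM}. The flat connection $\nabla_t+t(\Phi+\Phi^*)$ has a monodromy $\rho_t:\pi_1(X)\to G$.

As $t\to\infty$ the equation decouples away from finitely many points, and its solutions approach limiting configurations. This was established for smooth spectral curves by Mazzeo--Swoboda--Wei\ss--Witt \cite{MSWW16}, Fredrickson \cite{Fre18} and Mochizuki--Szab\'o \cite{MS23}, and in rank two by Mochizuki \cite{Moc16}. Sagman--Smillie \cite{SS25} give local estimates for arbitrary Higgs fields. Na \cite{Na23} treated $\SU(1,2)$, where the spectral curve is reducible. There the limit depends on parabolic weights, which are approached at the rate $1/\log t$.

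Less is known about $\rho_t$. For $\SL(2,\C)$, Ott--Swoboda--Wentworth--Wolf \cite{OSWW20} related limiting configurations to pleated surfaces in $\mathbb H^3$. They determined the bending up to $o(1)$ and the shear up to $o(t)$. Na asked for the corresponding objects for $\SU(1,2)$ and other groups of rank one \cite[\S1]{Na23}. A further basic problem is to say which representations occur along a ray, and whether they are eventually discrete or eventually non-discrete. We answer Na's question, and solve the second problem for almost every $\SL(2,\C)$-ray.

Let $q$ be the Hopf differential, a fixed positive multiple of $\operatorname{tr}\Phi^2$. We assume that its zero set $D$ is simple, and write $\sqrt q=dx+i\,dy$. We call $q$ \emph{saddle-free} if no horizontal trajectory joins a zero to a zero. This excludes countably many of the differentials $e^{i\theta}q$.

In \S\ref{sec:pleat} we describe a pleated surface in the symmetric space of $G$ by a saddle-free flat surface $q'$ and a \emph{bending datum} $b$. The datum consists of a flat bundle with compact structure group on the complement of the zeros, and an ideal triangle at each zero. The holonomy of the pleated surface is written $\Hol(q',b)$.

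\begin{thm}\label{thm:main}
Let $q$ be saddle-free with simple zeros, and let $U$ be a neighborhood of $D$. There are $t_0,C,c>0$, depending only on $(X,q,G,U)$, with the following property. For every polystable $G$-Higgs bundle with Hopf differential $q$ and every $t\ge t_0$,
\[
\rho_t=\Hol(q_t,b_t),
\]
where $q_t$ and $b_t$ satisfy:
\begin{enumerate}
\item $\sqrt{q_t}=t\,dx+\eta_t+i\,t^{-1}dy$. Here $\eta_t$ is a closed real $1$-form, with the same sign ambiguity as $dx$, which vanishes near $D$ and has $|\eta_t|_q\le Ce^{-ct}$.
\item Over $X-U$, the fibers of the flat bundle of $b_t$ are identified with those of a reduction of the unitary frame bundle. Its parallel transport along any path $\gamma$ in $X-U$ differs from that of $\nabla_t$ by at most $C(1+|\gamma|_q)e^{-ct}$.
\end{enumerate}
\end{thm}

The theorem is uniform over the whole Hitchin fiber. It gives Na's weights a geometric meaning. Ideal triangles in the complex hyperbolic plane are classified by their Cartan invariant $\mathbb A\in[-\pi/2,\pi/2]$ \cite{Gol99}.

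\begin{cor}\label{cor:cartan}
Let $(F,\beta,\gamma)$ be a stable $\SU(1,2)$ Higgs bundle with $q$ as above. Let $\lambda_p$, $p\in D$, be the parabolic weights of its limiting configuration \cite[Theorem 1.1]{Na23}. The Cartan invariant of the triangle of $b_t$ at $p$ satisfies
\[
\mathbb A_p(t)=-2\pi\lambda_p+O(1/\log t)\pmod\pi .
\]
Thus the triangles at the zeros of $\beta$ and $\gamma$ flatten into complex lines, and all the others become congruent.
\end{cor}

Let $g_s=\operatorname{diag}(e^s,e^{-s})$ be the Teichm\"uller flow. By (1), $q_t$ is exponentially close to $g_{\log t}\,q$. Hence a Higgs ray, although it diverges in the character variety, is typically recurrent modulo the mapping class group $\Mod$. This holds for every $G$ (Corollary~\ref{cor:rec}). For $\SL(2,\C)$ we obtain much more. Let $\cX$ be the $\SL(2,\C)$ character variety of $\pi_1(X)$. ``Almost every'' will refer to Lebesgue measure on the Hitchin base and Haar measure on the smooth fibers.

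\begin{thm}\label{thm:univ}
For every $X$ and almost every $\SL(2,\C)$-Higgs bundle on $X$, the following hold.
\begin{enumerate}
\item For every $\rho\in\cX$ there are $t_n\to\infty$ and $\phi_n\in\Mod$ such that $\phi_n\cdot\rho_{t_n}\to\rho$.
\item For every non-empty $\Mod$-invariant open set $W\subset\cX$,
\[
\liminf_{T\to\infty}\frac1{\log T}\int_1^T\mathbf 1_W(\rho_t)\,\frac{dt}t\ \ge\ m(W)>0 .
\]
Here $m$ is a probability measure on the invariant Borel subsets of $\cX$ that depends only on $g$. If $m(\partial W)=0$, the limit exists and equals $m(W)$.
\end{enumerate}
\end{thm}

So a single generic Higgs bundle, on an arbitrary fixed curve, approximates every representation of the surface group up to marking. The quasi-Fuchsian representations form a non-empty invariant open set, and so do those with dense image. We conclude:

\begin{cor}
For almost every $\SL(2,\C)$-Higgs bundle, $\rho_t$ is quasi-Fuchsian for a set of $t$ of positive lower logarithmic density. It has dense image in $\SL(2,\C)$ for another such set.
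\end{cor}

The proof of Theorem~\ref{thm:main} uses no gluing and no local model. By an estimate of the kind found by Minsky \cite{Min92}, the harmonic map sends horizontal leaves close to geodesics. We connect these geodesics by infinite products of unipotent elements. This produces an exactly flat bundle, which we compare with $\nabla_t$. Exponential accuracy is what makes Theorem~\ref{thm:univ} accessible: changing the marking at time $t$ magnifies errors by a factor of order $t$. The remaining ingredients are equidistribution in a torus bundle over the moduli space of flat surfaces, and the density of pleated representations.

The infinite products go back to Bonahon \cite{Bon96}; see also \cite{BD17}. In the language of flat surfaces they are the non-abelianization of Gaiotto--Moore--Neitzke \cite{GMN13}, developed for closed surfaces and $\SL(2,\C)$ in \cite{Fen15,BA26}. We give a self-contained version for all groups of rank one. The identification of shears with real periods is due to Thurston and Mirzakhani \cite{Mir08}. The torus extension of the Teichm\"uller flow is of the kind studied by Forni \cite{For22}.

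Two earlier results are similar in spirit to Theorem~\ref{thm:univ}. Gupta \cite{Gup14} showed that generic grafting rays are asymptotic to Teichm\"uller rays, and hence dense in moduli space. Lin--Markovi\'c \cite{LM26} use mapping classes to move a discrete faithful representation into a region of large Higgs fields. Neither concerns the monodromy along an individual Higgs ray.

We do not treat multiple zeros or horizontal saddle connections. For $G\ne\SL(2,\C)$ we also leave open which bending data occur as limits along a typical ray.

In \S\ref{sec:prelim} we fix notation. In \S\ref{sec:pleat} we construct pleated surfaces and show that their holonomies are dense in $\cX$. The main theorems are proved in \S\ref{sec:proof}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Groups of rank one}
Let $Y=G/K$ be the symmetric space, with base point $o$ and maximal sectional curvature $-1$. Let $\mathfrak g=\mathfrak k\oplus\mathfrak p$ be the Cartan decomposition. Fix a unit vector $H\in\mathfrak p$, and put $a_s=\exp sH$ and $A=\{a_s\}$. Let $M$ and $M'$ be the centralizer and normalizer of $A$ in $K$. Then $M'/M=\mathbb Z/2$, and $K$ acts transitively on the unit vectors at $o$ with stabilizer $M$.

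Let $\xi_\pm\in\partial Y$ be the endpoints of the geodesic $a_so$, and $N^\pm$ the unipotent radicals of their stabilizers. The group $N^+$ acts simply transitively on $\partial Y-\{\xi_+\}$, and
\begin{equation}\label{eq:contract}
|\log(a_{-s}ua_s)|\le e^{-s}|\log u|\qquad(u\in N^+,\ s\ge0).
\end{equation}
Conjugation by an element of $M'-M$ inverts $A$ and exchanges $N^+$ with $N^-$.

We call $F\in G$ a \emph{frame}. It is based at $Fo$ and lies on the geodesic $s\mapsto Fa_so$. The frames on an unoriented geodesic form a right $M'A$-torsor. The notation $1+O(\eps)$ means an element of $G$ within distance $O(\eps)$ of the identity.

\subsection{Harmonic maps}
A solution of Hitchin's equation is the same as a $\rho$-equivariant harmonic map $f:\widetilde X\to Y$. The unitary frame bundle and its connection $\nabla$ are pulled back from $G\to Y$, and $\Phi+\Phi^*$ is identified with $df$. We normalize the Hopf differential as $4\langle f_z,f_z\rangle dz^2$. For $(P,t\Phi)$ it equals $t^2q$.

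\subsection{Flat surfaces}
A \emph{flat surface} is a marked Riemann surface of genus $g$ with a holomorphic quadratic differential $q$ having simple zeros. They form a manifold $\cS$, on which $\Mod$ acts. Put $X^\circ=X-D$, and let $\R_q$ be the sign local system on $X^\circ$ in which $dx$ and $dy$ take values.

The monodromy of $\R_q$ around each zero is $-1$. Hence $H^1(X^\circ;\R_q)$ agrees with its compactly supported version. It is also the odd part of $H^1(\Sigma;\R)$, where $\Sigma\to X$ is the double cover defined by $\sqrt q$. The classes $([dx],[dy])$ are local coordinates on $\cS$.

Leaves will always be horizontal. Three \emph{separatrices} issue from each zero. Suppose $q$ is saddle-free. Then every infinite half-leaf is dense. A leaf that meets no zero, or a point on such a leaf, is called \emph{regular}. In $\widetilde X$, two of the three separatrices at a zero form a \emph{side}, which is a limit of regular leaves in the sector it bounds. Regular leaves and sides are called \emph{lines}.

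Let $J$ be a compact arc transverse to the leaves, possibly ending at a zero. A \emph{crossing} is a point where $J$ meets a separatrix. Its \emph{depth} is its distance along the separatrix from the zero. A horizontal segment of length one meets $J$ a bounded number of times, and there are $12g-12$ separatrices. Therefore
\begin{equation}\label{eq:count}
\#\{\text{crossings of $J$ with depth in }[n,n+1]\}\le C\qquad\text{for all }n,
\end{equation}
locally uniformly in $q$ and $J$.

\section{Construction of pleated surfaces}\label{sec:pleat}

\subsection{Bending data}

\begin{defn}\label{def:datum}
A \emph{bending datum} $b=(\cB,u)$ on a flat surface $q$ consists of (a) and (b), subject to (c).
\begin{enumerate}
\item[(a)] A flat principal $M'$-bundle $\cB$ on $X^\circ$, with an identification of $\cB/M$ with the double cover of oriented horizontal directions. Thus each frame $e\in\cB$ points along its leaf.
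\item[(b)] Along each separatrix $\sigma$, a parallel section $u_\sigma$ of $\cB\times_{\mathrm{Ad}}G$, such that $u_\sigma(e)\in N^+$ when $e$ points away from the zero.
\item[(c)] Carry a frame $e$ by parallel transport counterclockwise around a zero. Let $u_1,u_2,u_3$ be the values $u_\sigma(e)$ at the three separatrices, in order, and suppose the frame returns as $ek$. Then $u_1u_2u_3=k$.
\end{enumerate}
Replacing $M'$ by $M'A$ gives the notion of a \emph{pleating datum} $(\cQ,u)$.
\end{defn}

Choose $e$ in (c) so that $u_1,u_3\in N^+$ and $u_2\in N^-$. The element $k$ reverses the geodesic $Ao$. The \emph{triangle} at the zero is $(\xi_-,\xi_+,u_1\xi_-)$.

\begin{lem}\label{lem:triangle}
The solutions of $u_1u_2u_3=k$ in $N^+\times N^-\times N^+\times(M'A-MA)$ are parametrized by $u_1\in N^+-\{1\}$. Those with $k\in M'$ form a compact set. If $G=\SL(2,\C)$, each $k\in M'-M$ occurs in exactly one solution.
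\end{lem}

\begin{proof}
Fix $w\in M'-M$. The big Bruhat cell $N^-N^+MA$ is $\{F:F\xi_+\ne\xi_-\}$, and factorization in it is unique. It contains $u_1^{-1}w$ exactly when $u_1\ne1$. This gives the first statement.

Conjugation by $a_r$ shifts the $A$-component of $k$ by $\pm2r$. So the condition $k\in M'$ selects, continuously, one point in each $A$-orbit of $N^+-\{1\}$. The space of orbits is compact.

In $\SL(2,\C)$ the solutions are
$u_1=u_3=\left(\begin{smallmatrix}1&z\\0&1\end{smallmatrix}\right)$,
$u_2=\left(\begin{smallmatrix}1&0\\-1/z&1\end{smallmatrix}\right)$,
$k=\left(\begin{smallmatrix}0&z\\-1/z&0\end{smallmatrix}\right)$.
\end{proof}

It follows that the space $B(q)$ of isomorphism classes of bending data is compact. It depends only on the surface, the zeros and the germs of the separatrices. So the spaces $B(q)$ form a bundle $\fB\to\cS$ with a flat Gauss--Manin connection, preserved by $\Mod$.

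A bending datum on $q$ defines a pleating datum. Put $\cQ=\cB\times_{M'}M'A$, and declare $e\,a_{-x}$ parallel whenever $e$ is parallel in $\cB$. Here $x$ is a local horizontal coordinate oriented by $e$. Extend $u_\sigma$ from the zero by this new parallel transport. In a $\cB$-parallel frame it becomes
\begin{equation}\label{eq:stokes}
a_{-x}\,u_\sigma(e)\,a_x ,
\end{equation}
with $x$ measured from the zero. Relation (c) is preserved.

\subsection{Holonomy}
Let $q$ be saddle-free, and let $(\cQ,u)$ satisfy (a) and (b) with group $M'A$. We call it \emph{decaying} if there is $\kappa>0$ with the following property: in a parallel frame along any arc $J$ as in \eqref{eq:count}, the value $u_\sigma(e)$ at a crossing of depth $s$ is $1+O(e^{-\kappa s})$. By \eqref{eq:contract} and \eqref{eq:stokes}, the datum defined by $(q,b)$ is decaying.

Consider a path $\gamma$ in $X^\circ$ made of finitely many segments of regular leaves and transverse arcs with regular endpoints. For a parallel frame $e$ along $\gamma$, put
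\[
S(\gamma,e)=\prod_{\text{crossings}}u_\sigma(e)^{\pm1}.
\]
The product is ordered from left to right along $\gamma$. The exponent is $+1$ when $\sigma$ is crossed counterclockwise about its zero. By \eqref{eq:count} the product converges absolutely. If $\gamma$ is a loop along which $e$ returns as $ek$, put
\[
\hol(\gamma)=S(\gamma,e)\,k^{-1}.
\]

\begin{lem}\label{lem:hol}
For a decaying $(\cQ,u)$, the map $\hol$ is a homomorphism $\pi_1(X^\circ)\to G$. It factors through $\pi_1(X)$ if and only if \textup{(c)} holds at every zero.
\end{lem}

\begin{proof}
In a flow box, $S(\gamma,e)$ depends only on the leaves through the endpoints of $\gamma$. This gives homotopy invariance. Multiplicativity follows from $S(\gamma,ek)=k^{-1}S(\gamma,e)k$.

Represent a loop around a zero $p$ as follows: go towards $p$ along a vertical ray, go around $p$ on a small loop, and return. Let the small loop shrink. The product along the ray converges. All crossings of the small loop, except the three with the initial segments of the separatrices at $p$, have depth tending to infinity. By \eqref{eq:count} their contribution tends to $1$. So the holonomy is conjugate to $u_1u_2u_3k^{-1}$.
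\end{proof}

We write $\Hol(q,b)$ for the conjugacy class of the representation defined by $(q,b)$. The frames $S(\gamma,e)$ assign to each line in $\widetilde X$, equivariantly, a geodesic in $Y$. The three sides at a zero go to the sides of its ideal triangle. This is the \emph{pleated surface} of $(q,b)$. Clearly $\Hol$ is $\Mod$-equivariant, and it is unchanged if $dy$ is multiplied by a positive constant.

\begin{lem}\label{lem:cont}
The map $\Hol$ is continuous on the part of $\fB$ lying over saddle-free surfaces.
\end{lem}

\begin{proof}
Let $(q_n,b_n)\to(q,b)$, with all the surfaces saddle-free. Represent generators of $\pi_1(X)$ by loops of horizontal and vertical segments in $q$ with regular corners. Take nearby such loops in $q_n$.

Fix $T$ which is not the depth of any crossing. The crossings of depth less than $T$ are finitely many distinct points in the interiors of vertical segments. For large $n$ they persist in the same order, no new ones appear, and their factors converge. By \eqref{eq:contract}, \eqref{eq:count} and Lemma~\ref{lem:triangle}, the remaining factors change the product by $O(e^{-T})$, uniformly in $n$. Let $n\to\infty$ and then $T\to\infty$.
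\end{proof}

\subsection{Realized foliations}
Let $\rho:\pi_1(X)\to G$ be a representation, and $f:\widetilde X\to Y$ a continuous equivariant map. We say that $\rho$ \emph{realizes} a saddle-free $q$ if there are $\kappa,C>0$ such that
\[
d(f(z),f(z'))\ge\kappa s-C
\]
whenever $z,z'$ lie at distance $s$ on a regular leaf. This does not depend on $f$. The inequality passes to sides by continuity. So for each line $\ell$, the curve $f(\ell)$ lies within a uniform distance of a geodesic $\ell^*$.

\begin{prop}\label{prop:abel}
If $\rho$ realizes $q$, then $\rho$ is the holonomy of a decaying pleating datum $(\cQ,u)$ on $q$. The fiber of $\cQ$ at a regular point of $\ell$ is the set of frames on $\ell^*$.
\end{prop}

\begin{proof}
Let $\sigma$ be a separatrix in $\widetilde X$. The two sides containing $\sigma$ give geodesics with a common endpoint. Let $U_\sigma$ be the element of the horospherical subgroup at that endpoint which takes the first geodesic to the second, in counterclockwise order.

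There are finitely many separatrices modulo $\pi_1(X)$. Let $z\in\sigma$ have depth $s$, and let $F$ be a frame on either geodesic based at the point nearest to $f(z)$. Then \eqref{eq:contract} gives
\begin{equation}\label{eq:Udecay}
F^{-1}U_\sigma F=1+O(e^{-\kappa s}).
\end{equation}

Let $J\subset\widetilde X$ be a compact transverse arc from a regular leaf $\ell_0$ to a regular leaf $\ell_1$. The frames $F$ at its crossings lie in a compact subset of $G$. By \eqref{eq:count} and \eqref{eq:Udecay}, the product $V_J$ of the elements $U_\sigma^{\pm1}$, with later crossings on the left, converges absolutely. We claim that
\begin{equation}\label{eq:slither}
V_J\,\ell_0^*=\ell_1^* .
\end{equation}

The $O(T)$ crossings of depth at most $T$ cut $J$ into gaps. The interior of a gap can be slid horizontally for a distance $T$ in both directions without meeting a zero. So the images of the two lines bounding the gap stay a bounded distance apart for that long. The two corresponding geodesics therefore fellow-travel for a length $\kappa T-O(1)$ in both directions. As the curvature is at most $-1$, their endpoints are $O(e^{-\kappa T})$ apart in visual angle from a fixed point.

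At each of the chosen crossings, $U_\sigma^{\pm1}$ carries the geodesic on one side exactly to the geodesic on the other. The partial products lie in a compact set, so they are uniformly Lipschitz on $\partial Y$. Summing over the gaps, the truncated product takes $\ell_0^*$ to within $O(Te^{-\kappa T})$ of $\ell_1^*$. This proves \eqref{eq:slither}. The same argument applies when $\ell_0$ or $\ell_1$ is a side bounding $J$.

Define parallel transport of frames to be the identity along leaves and left multiplication by $V_J$ along $J$. This trivializes the bundle over each flow box, so it defines a flat $M'A$-bundle. The construction is equivariant and descends to a bundle $\cQ$ on $X^\circ$.

Put $u_\sigma(e)=e^{-1}U_\sigma e$. This takes the same value on both sides of $\sigma$. It satisfies (b), and it is decaying by \eqref{eq:Udecay}. The identity $U_\sigma e=e\,u_\sigma(e)$, applied to finite products and then in the limit, shows that parallel transport along a path $\gamma$ takes $e\in G$ to $e\,S(\gamma,e)$. If $\gamma$ covers a loop, this frame equals $\rho(\gamma)ek$. Hence $\hol(\gamma)=e^{-1}\rho(\gamma)e$. Relation (c) now follows from Lemma~\ref{lem:hol}.
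\end{proof}

To pass from a pleating datum to a bending datum, we consider $\cQ/M'$. This is a flat bundle of Euclidean lines; in Proposition~\ref{prop:abel} its fibers are the geodesics $\ell^*$. In a parallel trivialization oriented along the leaves, a section $\tau$ is a real function $x_\tau$. The holonomy around a zero is a reflection. Its fixed point is a parallel section near that zero, which we call the \emph{center}.

\begin{lem}\label{lem:section}
Let $\tau$ be a continuous section of $\cQ/M'$ which tends to the center at each zero, and suppose $x_\tau$ is strictly increasing along leaves. Then $(x_\tau,y)$ are natural coordinates of a saddle-free flat surface $q'$. Moreover $(\cQ,u)$ is the pleating datum defined by a bending datum on $q'$ whose flat bundle is $\cQ/A$.
\end{lem}

\begin{proof}
The maps $(x_\tau,y)$ are local homeomorphisms, and their transition maps have the form $\pm\mathrm{id}+\mathrm{const}$. Each of the three sectors at a zero maps to a half-plane sector. So they define a flat surface with the same leaves as $q$.

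The frames based at $\tau$ form an $M'$-bundle, which we identify with the flat bundle $\cQ/A$. If $e$ is a parallel section of it, then $e\,a_{-x_\tau}$ is parallel in $\cQ$. In frames based at the center, the element $k$ in (c) lies in $M'$. The values of $u_\sigma$ in these frames complete the bending datum.
\end{proof}

\subsection{Density of pleated representations}

\begin{prop}\label{prop:dense}
Suppose $\rho(\gamma)$ is loxodromic for every $\gamma\ne1$. Then $\rho=\Hol(q',b)$ for some saddle-free $q'$ and some $b\in B(q')$. For $G=\SL(2,\C)$, such representations are dense in $\cX$.
\end{prop}

\begin{proof}
\emph{Step 1: $\rho$ realizes some $q$.} Choose a flat surface $q_0$ which decomposes into horizontal cylinders \cite{DH75}. The cylinders lift to strips in $\widetilde X$. If $\gamma$ generates the stabilizer of a strip, then $f$ maps that strip into a bounded neighborhood of the axis of $\rho(\gamma)$. The position along the axis is a non-constant affine function of $x$, up to a bounded error.

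Generators $\gamma,\gamma'$ belonging to distinct strips do not commute, by the flat strip theorem. So $\rho([\gamma,\gamma'])$ is loxodromic. A commutator of elements fixing a common boundary point is never loxodromic. Hence the two axes have no common endpoint.

Let $q=e^{i\theta}q_0$ be saddle-free, with $\theta$ small. A regular leaf of $q$ crosses successive strips, and its length in each is at least a constant times $1/|\theta|$. Modulo $\pi_1(X)$ there are finitely many pairs of strips adjacent along a saddle connection. So at each transition the Gromov product of the two adjacent image segments is bounded independently of $\theta$. For small $\theta$, the local-to-global principle for broken geodesics shows that the images of the leaves are uniform quasi-geodesics.

\emph{Step 2: a monotone section.} Let $(\cQ,u)$ be given by Proposition~\ref{prop:abel}. Fix a vertical segment $I_0$ and a parallel section $\tau$ of $\cQ/M'$ over it. At each zero let $\tau$ be the center. These marked points lie within a bounded distance of the corresponding values of $f$. By the quasi-geodesic property, there is $T_0$ such that $x_\tau$ increases from one end to the other of any horizontal segment of length at least $T_0$ with endpoints in $I_0\cup D$.

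Choose $I\subset I_0$ with regular endpoints, so close to a regular point that every horizontal segment from $I$ to $I\cup D$ is longer than $T_0$. Keep $\tau$ only on $I\cup D$. Cut $X$ along $I$, and along the horizontal rays from the zeros and from the endpoints of $I$ until they first meet $I$. The complement is a finite union of rectangles whose vertical sides lie in $I$.

On each horizontal cut, extend $x_\tau$ affinely between its end values. It is then strictly increasing along the horizontal sides of each rectangle and constant along the vertical sides. Extend it over each rectangle by linear interpolation in $y$. Lemma~\ref{lem:section} gives $\rho=\Hol(q',b)$.

\emph{Step 3: density.} The variety $\operatorname{Hom}(\pi_1(X),\SL(2,\C))$ is irreducible \cite{RBC96}. For $\gamma\ne1$, the function $\operatorname{tr}\rho(\gamma)$ takes a value outside $[-2,2]$ at a Fuchsian representation. By the open mapping theorem, the preimage of $[-2,2]$ is nowhere dense. Baire's theorem completes the proof.
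\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

\subsection{Estimates for the harmonic map}\label{sec:est}
Let $f$ be an equivariant harmonic map with Hopf differential $t^2q$. In \S\S\ref{sec:est}--\ref{sec:pf1}, lengths are measured in the metric $t^2|q|$. Constants depend only on $(X,q,G,U)$ unless stated otherwise. Let $d(z)$ be the distance from $z$ to $D$, and put $f_1=t^{-1}f_x$ and $f_2=t^{-1}f_y$. Then
\[
|f_1|^2-|f_2|^2=1,\qquad\langle f_1,f_2\rangle=0 .
\]

\begin{lem}\label{lem:minsky}
Where $d\ge2$, we have $|f_2|+|\nabla df|\le Ce^{-d/2}$.
\end{lem}

\begin{proof}
Put $v=|f_2|^2$. Bochner's formula and the curvature bound give $\Delta v\ge2v(1+v)$. On a Euclidean disk of radius $r$, the function $12r^2(r^2-|z|^2)^{-2}$ is a supersolution of $\Delta v=2v^2$ and blows up at the boundary. Hence $v\le12/d^2$.

On the disk of radius $d-1$ about a given point, with coordinates $(z_1,z_2)$, compare $v$ with
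\[
12\bigl(\cosh\sqrt2z_1+\cosh\sqrt2z_2\bigr)/\cosh(d-1).
\]
This solves $\Delta v=2v$ and is at least $12$ on the boundary. So $v\le24/\cosh(d-1)$ at the center.

Since $df$ is bounded where $d\ge1$, its derivatives are bounded where $d\ge3/2$. The field $f_2$ satisfies the linear Jacobi equation, so interior estimates give $|\nabla f_2|\le Ce^{-d/2}$. Finally $\nabla_2f_1=\nabla_1f_2$ and $\nabla_1f_1=-\nabla_2f_2$.
\end{proof}

Over $X^\circ$ we have $f_1\ne0$. The frames $F$ with $Fo=f(z)$ and $F_*H=\pm f_1/|f_1|$ form a reduction $\cF$ of the unitary frame bundle to $M'$. Let $\nabla^{ab}$ be the connection on $\cF$ given by the $\mathfrak m$-component of $\nabla_t$. The other component of $\nabla_t$ is controlled by $\nabla(f_1/|f_1|)$, because $\operatorname{ad}H$ is injective on $\mathfrak k\ominus\mathfrak m$. So Lemma~\ref{lem:minsky} gives
\begin{equation}\label{eq:nab}
|\nabla_t-\nabla^{ab}|\le Ce^{-d/2}.
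\end{equation}
Along any path, a $\nabla^{ab}$-parallel frame satisfies
\begin{equation}\label{eq:MC}
F^{-1}dF=tH\,dx+O(e^{-d/2}),
\end{equation}
with $x$ oriented by $F$.

We may assume that $U$ is a union of small disks. The \emph{square} of radius $r$ at a zero is the set $\max(|tx|,|ty|)<r$. It is made of three rectangles, one in each sector. Fix $\delta>0$ so that, for $R=\delta t$, the squares of radius $3R$ are embedded, disjoint and contained in $U$. Let $Z$ be the complement of the squares of radius $R$, and put
\[
\eps=(1+R)e^{-R/2}.
\]

\begin{lem}\label{lem:shadow}
For large $t$, the representation $\rho_t$ realizes $q$. If $z\in Z$ lies on a line $\ell$, every $F\in\cF_z$ has the form $F'(1+O(\eps))$ with $F'$ on $\ell^*$. For two such points at distance $s$ along $\ell$, the corresponding frames $F'$ advance along $\ell^*$ by at least $s/2-1$.
\end{lem}

\begin{proof}
Each time $\ell$ passes through a square of radius $R$, it crosses one of the three rectangles. Replace that segment by a detour along the boundary of the rectangle, away from the zero. The new path lies in $Z$.

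Choose points $z_n$ on it at horizontal displacement $n\in\mathbb Z$ from $z$. Let $F_n$ be the $\nabla^{ab}$-parallel frames at these points, pointing forward. The path from $z_n$ to $z_{n+1}$ has length at most $1+2R$. By \eqref{eq:MC},
\[
F_n^{-1}F_{n+1}=a_1(1+O(\eps)).
\]

In the chart $v\mapsto\exp(v)\xi_+$ of $\partial Y$, with $v\in\mathfrak n^-$, the element $a_1$ is a linear contraction by a factor at most $e^{-1}$. For small $\eps$, each $F_n^{-1}F_{n+1}$ therefore maps a ball of radius $C\eps$ about $\xi_+$ into itself, contracting by a factor $1/2$. So $\xi^+=\lim_{n\to\infty}F_n\xi_+$ exists, and $F_n^{-1}\xi^+$ lies in that ball for every $n$. The inverse maps give a point $\xi^-$ in the same way.

Thus each $F_n$ is within $O(\eps)$ of a frame on the geodesic $(\xi^-,\xi^+)$, and consecutive frames advance by $1+O(\eps)$. The original line is within distance $R$ of the modified path, and $f$ is uniformly continuous. So $f(\ell)$ is a quasi-geodesic with constants independent of $\ell$, and $\ell^*=(\xi^-,\xi^+)$. These last constants may depend on $f$, which is allowed in the definition of realization.
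\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:pf1}
Let $(\cQ,u)$ be the pleating datum of $\rho_t$ from Proposition~\ref{prop:abel}. We compare its parallel transport with that of $\nabla^{ab}$.

Let $z_\sigma$ be the point of depth $R$ on a separatrix $\sigma$. Lemma~\ref{lem:shadow} applies to both sides through $z_\sigma$. So both of their geodesics are $O(\eps)$-close to that of a frame $F\in\cF_{z_\sigma}$, and therefore $F^{-1}U_\sigma F=1+O(\eps)$. Now let $z\in\sigma\cap Z$ have depth $s$; necessarily $s\ge R$. By \eqref{eq:contract} and the last statement of Lemma~\ref{lem:shadow},
\[
F^{-1}U_\sigma F=1+O(\eps e^{-(s-R)/2})\qquad(F\in\cF_z).
\]

Let $J\subset Z$ be a vertical segment of length at most one. For large $t$, a horizontal segment of length one meets $J$ at most once. So \eqref{eq:count} holds with a constant independent of $t$. By \eqref{eq:MC}, parallel frames of $\cF$ vary by $O(\eps)$ along $J$. Summing over the crossings gives
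\begin{equation}\label{eq:Vsmall}
F^{-1}V_JF=1+O(\eps)\qquad(F\in\cF_z,\ z\in J).
\end{equation}

For each $z\in X-U$, Lemma~\ref{lem:shadow} provides an $M'$-equivariant map $\iota_z:\cF_z\to\cQ_z$ with $F^{-1}\iota_z(F)=1+O(\eps)$. On a separatrix we use either adjacent side.

Let $\gamma$ be a path of length at most one in $X-U$, from $z$ to $z'$. It lies in a flow box contained in $Z$. Let $F'$ be the $\nabla^{ab}$-transport of $F\in\cF_z$, and put $s=t\int_\gamma dx$. By \eqref{eq:MC} we have $F'a_{-s}=F(1+O(\eps))$. By \eqref{eq:Vsmall}, the $\cQ$-transport of $\iota_z(F)$ is also $F(1+O(\eps))$. It lies on the same oriented geodesic as $\iota_{z'}(F')$. Hence it equals
\begin{equation}\label{eq:compare}
\iota_{z'}(F')\,a_{-s}\,k_\gamma,\qquad k_\gamma\in MA,\quad k_\gamma=1+O(\eps).
\end{equation}
The group $MA=M\times A$ has a bi-invariant metric, so these errors add under concatenation. Thus \eqref{eq:compare} holds for any path in $X-U$, with error $O(t(1+|\gamma|_q)\eps)$.

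Put $\cB=\cQ/A$. The $M$-component of \eqref{eq:compare}, together with \eqref{eq:nab}, gives statement (2).

For (1), choose a smooth section $\tau_0$ of $\cQ/M'$ whose position relative to the center is $tx$ near each zero. Then $\alpha=dx_{\tau_0}$ is a closed $\R_q$-valued form, equal to $t\,dx$ near $D$. The $A$-component of \eqref{eq:compare} shows that
\[
\int_\gamma(\alpha-t\,dx)=O(t\eps)
\]
on any fixed loop in $X-U$ that lifts to a closed loop in $\Sigma$. Finitely many such periods determine a class in $H^1(X^\circ;\R_q)$.

Fix a finite-dimensional space of compactly supported closed forms that maps isomorphically onto this cohomology group. The class of $\alpha-t\,dx$ is represented in it by a form $\eta_t$ with $|\eta_t|_q=O(t\eps)$. Write $\alpha-t\,dx-\eta_t=d\varphi$. Near each zero $\varphi$ is a parallel section of $\R_q$, so it vanishes there.

The section $\tau=\tau_0-\varphi$ has $dx_\tau=t\,dx+\eta_t$, which is positive along leaves for large $t$. Apply Lemma~\ref{lem:section} and rescale $dy$. Since $t\eps\le Ce^{-ct}$, the theorem follows.\qed

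\subsection{Cartan invariants}
Let $G=\SU(1,n)$, acting on $\C^{1,n}$ with a Hermitian form linear in the first variable. If null vectors $v_1,v_2,v_3$ represent the vertices of an ideal triangle, then
\[
\mathbb A=\arg\bigl(-\langle v_1,v_2\rangle\langle v_2,v_3\rangle\langle v_3,v_1\rangle\bigr).
\]

\begin{prop}\label{prop:cartan}
In Theorem~\ref{thm:main} for $\SU(1,n)$, give the subbundle $\ker\Phi$ over $X^\circ$ the connection induced by $\nabla_t$. The determinant of its holonomy along a fixed small counterclockwise circle about $p\in D$ is
\[
-e^{-2i\mathbb A_p(t)}+O(e^{-ct}).
\]
\end{prop}

\begin{proof}
In Definition~\ref{def:datum}(c), choose $v_1\in\xi_-$ and $v_2\in\xi_+$ with $\langle v_1,v_2\rangle=-1$, and put $v_3=u_1v_1$. The group $N^+$ fixes $v_2$, and $N^-$ fixes $v_1$. So $\langle v_2,v_3\rangle=-1$.

Write $kv_2=\mu v_1$. Since $k$ is unitary, $kv_1=\bar\mu^{-1}v_2$. Also
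\[
\mu\langle v_1,v_3\rangle=\langle u_1u_2v_2,u_1v_1\rangle=-1 ,
\]
so $\mathbb A_p=\arg\mu$. The determinant of $k$ on the span of $v_1,v_2$ is $-\mu/\bar\mu$. Its determinant on the orthogonal complement $\ker H$ is therefore $-e^{-2i\mathbb A_p}$.

Along the circle, Lemma~\ref{lem:minsky} shows that in frames of $\cF$ the subbundle $\ker\Phi$ is exponentially close to $\ker H$. It also shows that the projection onto $\ker\Phi$ has exponentially small covariant derivative. Now apply Theorem~\ref{thm:main}(2), with $U$ inside the circle.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cartan}]
We use \cite[Theorem 1.1 and \S4.5]{Na23}. Put $L=\det F^*$, and identify $F$ with $L^{-2}K_X\oplus LK_X$ over $X^\circ$. After a constant diagonal rescaling, the harmonic metrics converge to $h_L^{-2}h_K\oplus h_Lh_K$ at the rate $O(1/\log t)$, in $C^1$ on compact sets. Both $h_L$ and $h_K$ are flat. In a coordinate $\zeta$ centered at $p$, local generators of $L$ and $K_X$ have norms comparable to $|\zeta|^{\lambda_p}$ and $|\zeta|^{-1/2}$.

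The first summand is $\ker\Phi$, and the rescaling does not change its connection. Its limiting holonomy about $p$ is $\exp(2\pi i(2\lambda_p+\frac12))=-e^{4\pi i\lambda_p}$. Comparison with Proposition~\ref{prop:cartan} gives the formula. The weights are $\pm\frac14$ at the zeros of $\beta$ and $\gamma$, and take a common value in $(-\frac14,\frac14)$ at the other zeros. This gives the last statement.
\end{proof}

\subsection{Teichm\"uller geodesics}
Let $\cS_1\subset\cS$ be the locus of area one, and $\mu_{MV}$ the Masur--Veech probability measure on $\cS_1/\Mod$. Rescaling $t$ by a constant, we may assume that $q\in\cS_1$.

\begin{lem}\label{lem:base}
For every $X$ and almost every $q\in H^0(X,K_X^2)$, normalized to area one, the forward $g_s$-orbit of $q$ equidistributes with respect to $\mu_{MV}$.
\end{lem}

\begin{proof}
By Masur and Veech \cite{Mas82,Vee86}, the flow is ergodic, and almost every vertical foliation is uniquely ergodic and has no saddle connection. By \cite{Mas80}, two Teichm\"uller rays sharing such a vertical foliation are asymptotic, after a shift of time. The differential at time $s$ depends continuously on the points of the ray at times $s$ and $s+1$. So if one of the two orbits equidistributes, so does the other.

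In a period chart, the vertical foliation is determined by $[dx]$, and the cone over $\mu_{MV}$ is Lebesgue measure. By Fubini's theorem, the orbit equidistributes whenever $[dx]$ lies outside a null set.

Finally, $q\mapsto[dx]$ is a local diffeomorphism on the differentials in $H^0(X,K_X^2)$ with simple zeros. Indeed its derivative is $\dot q\mapsto[\operatorname{Re}(\dot q/2\sqrt q)]$, which is an isomorphism by the Hodge decomposition on $\Sigma$.
\end{proof}

A form of $q$-norm at most $Ce^{-ct}$ has norm at most $Cte^{-ct}$ in the metric of $g_{\log t}\,q$. When $g_{\log t}\,q$ lies in a fixed compact subset of $\cS_1/\Mod$, it has a basis of cycles of bounded length. At such times, Theorem~\ref{thm:main}(1) gives
\begin{equation}\label{eq:close}
\operatorname{dist}(q_t,\,g_{\log t}\,q)=O(te^{-ct})
\end{equation}
in local period coordinates.

\begin{cor}\label{cor:rec}
Let $G$ be any group of rank one as above. For almost every $q\in H^0(X,K_X^2)$ and every polystable $G$-Higgs bundle with Hopf differential $q$, the following holds. For each saddle-free $q'\in\cS$ there are $b\in B(q')$, $t_n\to\infty$ and $\phi_n\in\Mod$ such that
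\[
\phi_n\cdot\rho_{t_n}\to\Hol(q',b).
\]
\end{cor}

\begin{proof}
Rescale $dy$ so that $q'\in\cS_1$. By Lemma~\ref{lem:base} there are $t_n\to\infty$ and $\phi_n$ with $\phi_n\cdot g_{\log t_n}q\to q'$. By \eqref{eq:close}, also $\phi_n\cdot q_{t_n}\to q'$. The fibers of $\fB$ are compact, so a subsequence of $\phi_n\cdot b_{t_n}$ converges. Apply Lemma~\ref{lem:cont}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:univ}}
Now let $G=\SL(2,\C)$, so that $M=\mathrm U(1)$. By Lemma~\ref{lem:triangle}, a bending datum is determined by its flat bundle. Hence $B(q)$ is a torsor under the first cohomology of $X^\circ$ with coefficients in $\mathrm U(1)$, twisted by the sign. As $X^\circ$ retracts to a graph, this group is a connected torus
\[
\mathbb T_q=H^1(X^\circ;\R_q)/\Lambda_q ,
\]
with $\Lambda_q$ a lattice. We lift $g_s$ to $\fB$ by the Gauss--Manin connection. Let $\nu$ be the probability measure on $(\fB|_{\cS_1})/\Mod$ given by $\mu_{MV}$ on the base and Haar measure on the fibers. Define
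\[
m(W)=\nu(\Hol^{-1}W).
\]

\begin{lem}\label{lem:torus}
If the orbit of $q$ equidistributes with respect to $\mu_{MV}$, then for almost every $b\in B(q)$ the orbit of $(q,b)$ equidistributes with respect to $\nu$.
\end{lem}

\begin{proof}
Trivialize $\fB$ over a small open set $V\subset\cS_1$ by the Gauss--Manin connection. It suffices to test against countably many functions
\[
\Psi=\sum_{\phi\in\Mod}(\psi\chi_k)\circ\phi ,
\]
where $\psi\in C_c(V)$ and $\chi_k$ is the character given by an element $k$ of the dual lattice. For $k=0$ the claim is the hypothesis. For $k\ne0$ we must show that the time average of $\Psi$ tends to zero.

The set where $\langle k,[dx]\rangle=0$ is closed and null in $V$. By equidistribution in the base, we may cut off $\psi$ near this set at an arbitrarily small cost. So assume that
\[
C^{-1}\le|\langle k,[dx]\rangle|\le C\qquad\text{on the support of }\psi .
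\]

For each $s$, the function $b\mapsto\Psi(g_s(q,b))$ is a sum of boundedly many characters $\chi_{k'}$ of $B(q)$, with bounded coefficients. Each $k'$ is obtained by transporting $k$ back to $q$. The flow multiplies $[dx]$ by $e^s$, so
\[
C^{-1}\le e^s\,|\langle k',[dx]_q\rangle|\le C .
\]
Thus the same character cannot occur at two times more than $2\log C$ apart, and the functions at two such times are orthogonal in $L^2(B(q))$. Therefore
\[
\Bigl\|\frac1S\int_0^S\Psi(g_s(q,\cdot))\,ds\Bigr\|_{L^2}^2=O(1/S).
\]
These bounds are summable along $S=n^2$, so the averages tend to zero almost everywhere along this sequence. Since $\Psi$ is bounded, they tend to zero for all $S\to\infty$.
\end{proof}

We next identify the bending along a ray. Since $q$ has simple zeros, the Higgs bundle is the direct image of a line bundle on the smooth spectral curve $\Sigma$. We use the following result of \cite{MSWW16}, in the form of \cite[Theorem 1.7]{MS23}. The harmonic metrics $h_t$ converge exponentially fast, with all derivatives on compact subsets of $X^\circ$, to a metric $h_\infty$. This metric is the direct image of a flat metric on the spectral line bundle, with fixed parabolic weights at the ramification points.

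The connection of $h_\infty$ is flat and preserves the pair of orthogonal eigenlines of $\Phi$. It therefore defines a point $b_\infty\in B(q)$. Twisting the spectral line bundle by an odd flat unitary line bundle translates $b_\infty$ by the corresponding class. So the map from the Hitchin fiber to $B(q)$ is equivariant for the transitive actions of $H^1(X^\circ;\R_q)$. In particular it takes Haar measure to Haar measure.

By Lemma~\ref{lem:minsky}, the frames of $\cF$ are exponentially close to eigenframes of $\Phi$ on $X-U$. Apply Theorem~\ref{thm:main}(2) to a fixed set of generators of $\pi_1(X^\circ)$. We obtain
\[
b_t=b_\infty+[\eta_t'],\qquad|\eta_t'|_q\le Ce^{-ct},
\]
for a compactly supported closed form $\eta_t'$. The argument for \eqref{eq:close} applies to $\eta_t'$ as well. Hence, at the times when $g_{\log t}\,q$ lies in a fixed compact set modulo $\Mod$,
\begin{equation}\label{eq:close2}
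\operatorname{dist}\bigl((q_t,b_t),\,g_{\log t}(q,b_\infty)\bigr)=O(te^{-ct}).
\end{equation}
By Lemmas~\ref{lem:base} and~\ref{lem:torus}, for almost every Higgs bundle $q$ is saddle-free and the orbit of $(q,b_\infty)$ equidistributes with respect to $\nu$. Fix such a Higgs bundle.

Let $W\subset\cX$ be non-empty, open and invariant. By Lemma~\ref{lem:cont} there is an invariant open set $O\subset\fB$ whose saddle-free part is $\Hol^{-1}W$. By Proposition~\ref{prop:dense}, and a rescaling of $dy$, the set $O$ meets the locus of area one. The measure $\nu$ has full support, and almost every surface is saddle-free. So
\[
m(W)=\nu(O)>0 .
\]

Let $O_0$ be a compact subset of $O/\Mod$. If $t$ is large and $g_{\log t}(q,b_\infty)\in O_0$, then $(q_t,b_t)\in O$ by \eqref{eq:close2}. As $q_t$ is saddle-free, Theorem~\ref{thm:main} gives $\rho_t\in W$. Exhaust $O/\Mod$ by such compact sets and use equidistribution in the time $s=\log t$. This proves the inequality in (2).

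If $m(\partial W)=0$, the same inequality for $\cX-\overline W$ shows that the limit exists and equals $m(W)$.

Finally, given $\rho\in\cX$, apply (2) to $W=\Mod\cdot W_n$, where $W_n$ runs through a basis of open neighborhoods of $\rho$. This proves (1).\qed

\end{document}
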